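\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Luck's irrelevance criterion and conformal invariance\\ for aperiodic planar Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

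\begin{document}
\maketitle

\begin{abstract}
We study the Ising model on $\Z^2$ with a weak, deterministic, aperiodic modulation of the couplings in both directions. We assume that the wandering exponent of the local patterns lies below the threshold $1/2$ of Luck's criterion. This covers Fibonacci and other Pisot substitution structures, a class of cut-and-project quasicrystals, and finitely differentiable quasi-periodic couplings. We show that the transition is sharp, that the correlation length exponent is $\nu=1$, and that the specific heat diverges logarithmically. At the critical point the Fortuin--Kasteleyn interface converges, after a linear change of coordinates, to $\mathrm{SLE}_{16/3}$. The main step is a multiscale construction of bounded zero modes of a lattice Dirac operator, in which a Ward identity leaves only one relevant coupling.
\end{abstract}

\tableofcontents

\section{Introduction}

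Quasicrystals are ordered but not periodic, and it is natural to ask whether their phase transitions are those of ordinary crystals. In 1993 Luck \cite{L1,L2} proposed an answer, extending the argument of Harris \cite{H} for random media. Suppose that the sum of the couplings over $N$ sites deviates from its mean by $N^{\omega}$. Then a weak modulation should not affect the critical behavior if $\omega<1-1/(d\nu)$, where $d$ is the dimension and $\nu$ the correlation length exponent of the pure model. For the planar Ising model the condition is $\omega<1/2$.

The exact results supporting this prediction concern special models. Layered couplings reduce to a one-dimensional problem. There, the Fibonacci sequence gives a logarithmic specific heat \cite{T}, while sequences at or above the threshold give different exponents \cite{L2,HGB}. On rhombic tilings with the fine-tuned Z-invariant couplings, conformal invariance follows from \cite{CS}. Neither approach applies to a generic modulation in two directions.

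The closest earlier work is that of Gallone and Mastropietro \cite{GM}, on analytic quasi-periodic couplings with one Diophantine frequency in each direction. They found the asymptotics of the critical energy correlations, with Onsager's exponents, and a stretched exponential bound away from criticality. Their expansion compensates small divisors by the exponential decay of Fourier coefficients. The couplings of a quasicrystal take finitely many values, and their Fourier coefficients are typically not even summable. Moreover, \cite{GM} does not treat spin correlations or conformal invariance.

Conformal invariance was established for the square lattice in \cite{Sm,CDHKS}, and for all periodic models by Chelkak \cite{Ch}, using s-embeddings. Chelkak's theorem and its extension by Park \cite{P} assume that one is given an embedding which stays within $O(1)$ lattice spacings of a plane, or of a maximal surface. For prescribed non-periodic couplings, the existence of a suitable embedding is the main difficulty. Recently, \cite{OA} obtained the $\mathrm{SLE}_{16/3}$ limit for weak, independent, two-valued random bonds. That argument uses the independence and the symmetries of the disorder.

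In this paper we prove irrelevance below Luck's threshold for a general class of deterministic modulations, with no assumption of symmetry, self-duality or smoothness. Our first result concerns the neighbourhood of the critical point: the transition is sharp, the spin correlation length is of order $(\beta_c-\beta)^{-1}$, and the specific heat is of order $\log(1/|\beta-\beta_c|)$. As far as we know, this was open for every non-layered Fibonacci model without an exact solution. Our second result is the convergence of the critical interface to $\mathrm{SLE}_{16/3}$, which is new also for the analytic models of \cite{GM}.

The guiding idea comes from the work of Caragiulo, Mastropietro and Porta \cite{CMP} on quasi-periodic topological insulators. They show by multiscale analysis that, after one relevant parameter is tuned, a massless fermion survives the modulation up to an oscillating amplitude $Z(x)$ and a change of velocities. Lattice Ward identities then express the velocities as averages of bilinears in $Z$, so that the non-universal quantities cancel. We construct such an amplitude for the Ising fermion, working in position space so that no Fourier expansion of the disorder is needed. The conserved currents built from $Z$ form an s-embedding, and their averages give the conformal structure of the limit.

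Several other ingredients are borrowed. Multiplicative corrections of an approximate zero mode go back to Kozlov \cite{Ko}, and tuning by nested intervals to Bleher and Sinai \cite{BS}. Crossing estimates are taken from Mahfouf \cite{Ma}. Since our embedding is only known to be flat up to $o(R)$ on scale $R$, we give a separate proof of the convergence of Smirnov's observable. It combines compactness in the style of \cite{AL}, the comparison principle of Park and Chelkak \cite[Proposition 2.11]{Ch}, and a touching argument as in \cite{BaS}.

Our results are restricted to weak modulation, and say nothing at or above the threshold. We also do not compute the magnetic exponents; the strong crossing estimates of \cite{CW} suggest a route to them through the full loop ensemble.

Section \ref{sec:model} defines the model and Section \ref{sec:main} states the results. The zero modes are constructed in Section \ref{sec:RG}, and the two theorems are proved in Sections \ref{sec:exp} and \ref{sec:limit}. Appendix \ref{app:ex} checks the assumption in the examples.

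\section{The model}\label{sec:model}

\subsection{The Hamiltonian and the Gibbs state}

For $x\in\Z^2$ let $|x|$ be the sup norm, and let $\Lambda_R(y)=\{x:|x-y|\le R\}$. The spins $\sigma_x=\pm1$ have the formal Hamiltonian
\begin{equation}
\mathcal H=-\sum_{x\in\Z^2}\sum_{i=1,2}\big(J_i+\lambda\varphi_i(x)\big)\sigma_x\sigma_{x+e_i}=:-\sum_eJ_e\,\mathcal E_e ,
\end{equation}
with $J_1,J_2>0$ and $\varphi_1,\varphi_2$ bounded. We write $\langle\cdot\rangle_\beta$ and $\langle\cdot\rangle^+_\beta$ for the infinite volume states with free and plus boundary conditions. For $\lambda=0$ the critical point $\beta_0$ solves $\sinh(2\beta_0J_1)\sinh(2\beta_0J_2)=1$. The specific heat at $x$ is
\begin{equation}
\mathcal C_x(\beta)=\beta^2\sum_{e}\sum_fJ_eJ_f\,\langle\mathcal E_e;\mathcal E_f\rangle_\beta ,
\end{equation}
where $e$ runs over the two edges $\{x,x+e_i\}$, $f$ over all edges, and the semicolon denotes truncation.

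A \emph{test function on scale $R$} is a function $\chi:\Z^2\to\R$, supported in some $\Lambda_R(y)$, whose discrete derivatives satisfy $|\nabla^j\chi|\le R^{-2-j}$ for $0\le j\le4$.

\begin{assumption}[Luck's condition]\label{ass}
There are an integer $K\ge2$, a number $\kappa\in(0,1]$, and an increasing family $(\cA_r)_{r\ge1}$ of real vector spaces of bounded functions on $\Z^2$, containing the constants, such that for all $r\ge1$:
\begin{itemize}
\item[(i)] if $f,g\in\cA_r$ and $|y|\le r$, then $fg$ and $f(\cdot+y)$ belong to $\cA_{Kr}$;
\item[(ii)] every $f\in\cA_r$ has a mean $\Av f$ such that, for all test functions on scales $R\ge r$,
\begin{equation}\label{eq:luck}
\Big|\sum_x\chi(x)\big(f(x)-\Av f\big)\Big|\le K(r/R)^{1+\kappa}\|f\|_\infty ;
\end{equation}
\item[(iii)] there are $\varphi_{i,r}\in\cA_r$ with $\|\varphi_i-\varphi_{i,r}\|_\infty\le Kr^{-1-\kappa}$.
\end{itemize}
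\end{assumption}

\begin{remark}\label{rem:ass}
\begin{itemize}
\item[(i)] For a quasicrystal, $\cA_r$ consists of the functions of the pattern within distance $r$ of $x$. Then \eqref{eq:luck} is the only real condition. It says that sums over $N=R^2$ sites fluctuate at most like $N^\omega$, with $\omega=(1-\kappa)/2<1/2$.
\item[(ii)] Our formulation of the criterion involves all local patterns, because products of nearby couplings are generated under renormalization. It uses smooth weights, because a sharp cutoff produces boundary terms of order $R$ even for periodic couplings.
\item[(iii)] The uniform closure $\cA$ of $\bigcup_r\cA_r$ is a translation-invariant algebra, and $\Av$ extends to it as a translation-invariant functional of norm one. If $f\in\cA$ and $\rho_n\to\infty$, then $f(y_n+\lfloor\rho_n\,\cdot\,\rfloor)$ converges weakly to $\Av f$, for any $y_n\in\Z^2$.
\end{itemize}
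\end{remark}

\begin{proposition}[Examples]\label{prp:ex}
Assumption \ref{ass} holds in the following cases.
\begin{itemize}
\item[(a)] \emph{Substitutions.} $\varphi_i(x)$ is any function of the letters of $w^{(1)}$ near $x_1$ and of $w^{(2)}$ near $x_2$, within a fixed distance. Each $w^{(j)}$ belongs to the subshift of a primitive substitution whose induced matrix on two-letter words has all non-Perron eigenvalues in the open unit disc. This includes every Pisot substitution whose images begin with a common letter, such as Fibonacci and Tribonacci.
\item[(b)] \emph{Discrete planes.} $\varphi_i(x)$ is any function of finitely many increments $\lfloor\vartheta+\alpha\cdot(x+y)\rfloor-\lfloor\vartheta+\alpha\cdot x\rfloor$, where $\alpha\in\R^2$ satisfies $\dist(\alpha\cdot x,\Z)\ge c|x|^{-2}$ for $x\in\Z^2\setminus\{0\}$.
\item[(c)] \emph{Quasi-periodic couplings.} $\varphi_i(x)=F_i(\vartheta+x_1\alpha_1+x_2\alpha_2)$, where $F_i\in C^s(\R^d/\Z^d)$, $\dist((n\cdot\alpha_1,n\cdot\alpha_2),\Z^2)\ge c|n|^{-\tau}$ for $n\in\Z^d\setminus\{0\}$, and $s>\tau$.
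\end{itemize}
\end{proposition}

\subsection{Random clusters and interfaces}

The FK model gives to a set of open edges the weight $2^{\#\text{clusters}}\prod_{e\text{ open}}(e^{2\beta J_e}-1)$. We use freely its coupling with the spins, duality, the FKG inequality, and monotonicity in $\beta$ and in the boundary conditions \cite{Gr}.

A \emph{vertex} is a site $v^\circ\in\Z^2$ or a dual site $v^\bullet\in\Z^2+(\frac12,\frac12)$. A \emph{corner} is a segment from a site to a nearest dual site. The corners cut the plane into squares, called \emph{quads}. The diagonals of a quad are an edge $e$ and its dual edge.

A \emph{Dobrushin domain} $(\Omega,a,b)$ is a Jordan domain bounded by a path of edges (the wired arc), a path of dual edges (the free arc), and two corners $a,b$ joining their ends. The edges of the wired arc are open, those crossing the free arc are closed, and those whose quads lie in $\overline\Omega$ are sampled with the FK weight. The \emph{interface} $\Gamma$ runs from $a$ to $b$ through midpoints of corners. It separates the cluster of the wired arc from the dual cluster of the free arc.

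\section{Main result}\label{sec:main}

\begin{theorem}[Critical behavior]\label{thm:exp}
Under Assumption \ref{ass} there are $\lambda_0,t_0,c,C>0$ and, for $|\lambda|\le\lambda_0$, a number $\beta_c=\beta_c(\lambda)$, tending to $\beta_0$ as $\lambda\to0$, with the following properties. Write $t=\beta-\beta_c$ and $n=|x-y|\ge1$.
\begin{itemize}
\item[(i)] If $\beta\le\beta_c$ then $\langle\sigma_x\rangle^+_\beta=0$ for all $x$. If $\beta>\beta_c$ then $\inf_x\langle\sigma_x\rangle_\beta^+>0$. Moreover $cn^{-C}\le\langle\sigma_x\sigma_y\rangle_{\beta_c}\le Cn^{-c}$.
\item[(ii)] For $-t_0\le t<0$,
\begin{equation}\label{eq:nu}
c\,n^{-C}e^{-C|t|n}\le\langle\sigma_x\sigma_y\rangle_\beta\le C\,n^{C}e^{-c|t|n}.
\end{equation}
\item[(iii)] For $0<|t|\le t_0$ and all $x$,
\begin{equation}\label{eq:heat}
c\log(1/|t|)\le\mathcal C_x(\beta)\le C\log(1/|t|).
\end{equation}
\end{itemize}
\end{theorem}

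\begin{theorem}[Conformal invariance]\label{thm:sle}
In the setting of Theorem \ref{thm:exp}, let $\beta=\beta_c$. There is an invertible real-linear map $\mathsf M:\R^2\to\C$, $\mathsf Mx=\mathsf v_1x_1+\mathsf v_2x_2$, with the following property. Let $\Omega$ be a bounded Jordan domain with distinct boundary points $a,b$. Let $(\Omega_\delta,a_\delta,b_\delta)$ be Dobrushin domains such that the two arcs of $\delta\Omega_\delta$ converge, as curves, to the two arcs of $\partial\Omega$ from $a$ to $b$. Then, as $\delta\to0$, the curve $\delta\,\mathsf M\Gamma_\delta$ converges in law, uniformly up to reparametrization, to chordal $\mathrm{SLE}_{16/3}$ in $\mathsf M\Omega$ from $\mathsf Ma$ to $\mathsf Mb$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The strength $\lambda$ is fixed while $\delta\to0$ or $t\to0$, and there is no average over the modulation.
\item[(ii)] The velocities $\mathsf v_i$, given by \eqref{eq:vel}, are the only trace of the modulation in the limiting curve.
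\end{itemize}
\end{remark}

\subsection{Sketch of the proof}

Fermionic correlations solve a lattice Dirac equation $D_\beta\psi=0$ for a two-component field. For the pure critical operator $D_0$, all constants are solutions. We look for a $2\times2$ matrix function $Z$, uniformly close to the identity, with $D_{\beta_c}Z=0$.

Suppose that the error $E=D_\beta Z$ depends on the pattern on scale $r$. It acts as a mass, so it is harmless only if it is much smaller than $1/r$. A multiplicative correction of $Z$ replaces $E$ by its average on scale $Lr$. By \eqref{eq:luck} this reduces its fluctuating part by $L^{-1-\kappa}$, which beats the required factor $L^{-1}$. This is where Luck's threshold enters. The mean of $E$ has four components. A Ward identity controls three of them, and the fourth is tuned by the choice of $\beta$.

After the substitution $\psi=Zw$, the modulation multiplies only derivatives of $w$. Such a perturbation is bounded relative to $D_0$. This gives a gap of order $|\beta-\beta_c|$, from which we derive Theorem \ref{thm:exp}, and interior regularity at $\beta_c$. The conservation laws then force scaling limits of solutions to be holomorphic in the variable $\mathsf Mx$. A comparison argument identifies their boundary values and yields Theorem \ref{thm:sle}.

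\section{Renormalization group analysis}\label{sec:RG}

The constants $c,C$ depend only on $J_1,J_2$, $\|\varphi_i\|_\infty$, $K$ and $\kappa$. A small parameter $\eps$ will be fixed in terms of these data; constants multiplying $\eps$ never depend on it. We write $\cO(a)$ for a linear operator of bounded range whose matrix elements are at most $Ca$. Matrices carry the Euclidean norm.

\subsection{The Dirac equation and the Ward identity}

Define $\theta_e\in(0,\pi/2)$ by $\tan(\theta_e/2)=e^{-2\beta J_e}$. A \emph{lift} of a corner is a determination of $\arg(v^\bullet-v^\circ)$. A \emph{spinor} is a function of lifted corners which changes sign when the argument increases by $2\pi$. In the quad of $e$, let $p_{ij}$ be the corner with ends $v_i^\bullet,v_j^\circ$, for $i,j\in\{0,1\}$. We call a spinor a \emph{solution} if it satisfies the propagation equation \cite{CCK,Ch}
\begin{equation}\label{eq:prop}
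X(p_{ij})=\cos\theta_e\,X(p_{i,1-j})+\sin\theta_e\,X(p_{1-i,j}),
\end{equation}
where the arguments on the right differ by $\pm\pi/2$ from the one on the left.

Let $X_j(x)$ be the value at the corner starting from $x$ with argument $(2j+1)\pi/4$, and let $\theta_i(x)$ be the angle of $\{x,x+e_i\}$. With $\mathsf R(\theta)=\left(\begin{smallmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{smallmatrix}\right)$, equation \eqref{eq:prop} takes the network form (compare \cite{MC})
\begin{equation}\label{eq:net}
\begin{split}
\binom{X_1(x+e_1)}{X_3(x)}&=\mathsf R\big(\theta_1(x)\big)\binom{X_0(x)}{X_2(x+e_1)},\\
\binom{X_1(x)}{X_3(x+e_2)}&=\mathsf R\big(\tfrac\pi2-\theta_2(x)\big)\binom{X_0(x)}{X_2(x+e_2)} .
\end{split}
\end{equation}
The two lines express the odd components $(X_1,X_3)$ as $U_1\psi$ and $U_2\psi$, where $\psi=(X_0,X_2)$ collects the even ones. Hence solutions correspond to the kernel of $D_\beta:=U_1-U_2$.

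\paragraph{The pure model.} Let $D^0_t$ be this operator for $\lambda=0$ and $\beta=\beta_0+t$, and let $D_0=D^0_0$. With $\mathsf c_i=\cos\theta_i$ and $\mathsf s_i=\sin\theta_i$, its symbol is
\begin{equation}\label{eq:symbol}
\hat D^0_t(k)=\begin{pmatrix}\mathsf c_1e^{-ik_1}-\mathsf s_2&\mathsf s_1-\mathsf c_2e^{ik_2}\\ \mathsf c_2e^{-ik_2}-\mathsf s_1&\mathsf c_1e^{ik_1}-\mathsf s_2\end{pmatrix}.
\end{equation}
At $\beta_0$ we have $\theta_1+\theta_2=\pi/2$, and both angles have negative derivative in $\beta$. Thus, for small $t$ and $k\in[-\pi,\pi]^2$, the matrix $\hat D^0_t(k)^*\hat D^0_t(k)$ is the scalar
\begin{equation}\label{eq:ell}
2-2\sin(\theta_1+\theta_2)+\mathsf c_1\mathsf s_2|e^{ik_1}-1|^2+\mathsf s_1\mathsf c_2|e^{ik_2}-1|^2\asymp t^2+|k|^2 .
\end{equation}
At $t=0$, both $U_1$ and $U_2$ act on constants as $\Theta:=\mathsf R(\theta_1)$, so $D_0$ annihilates constants.

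\paragraph{Dressing.} Suppose that $|\lambda|+|\beta-\beta_0|\le\eps$, and let $Z$ be a real $2\times2$ matrix function with $\|Z-1\|_\infty\le2\eps$. We have
\[
D_\beta(Zw)(x)=(D_\beta Z)(x)\,w(x)+\sum_yD_\beta(x,y)Z(y)\big(w(y)-w(x)\big).
\]
Comparing with the same formula for $D_0$ and $Z=1$, we get
\begin{equation}\label{eq:dress}
D_\beta(Zw)=(D_\beta Z)\,w+D_0w+\cO(\eps)\nabla w .
\end{equation}

\paragraph{Conservation law.} The matrices in \eqref{eq:net} are rotations. So any two solutions satisfy, in every quad,
\begin{equation}\label{eq:cons}
(XY)(p_{00})+(XY)(p_{11})=(XY)(p_{01})+(XY)(p_{10}).
\end{equation}
On a simply connected region we can therefore define a function $H[X,Y]$ of the vertices, up to a constant, by
\begin{equation}
H[X,Y](v^\bullet)-H[X,Y](v^\circ)=X(p)Y(p),\qquad p=(v^\circ,v^\bullet).
\end{equation}
We set $H[X]=H[X,X]$; this is Smirnov's primitive \cite{Sm}.

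For integer $r\ge1$, introduce the norms
\[
\|f\|_{[r]}=\sup_y\Big(r^{-2}\sum_{x\in\Lambda_r(y)}|f(x)|^2\Big)^{1/2}.
\]
They satisfy $\|f\|_{[r]}\le3\|f\|_\infty$ and $\|f\|_{[R]}\le C\|f\|_{[r]}$ for $R\ge r$. Also $|\Av f|\le\|f\|_{[r]}$ for $f\in\cA$, since averaging over a box preserves the mean. Let $\mathsf J=\mathsf R(\pi/2)$, and define the \emph{mass} of a matrix function by $m(E)=\frac12\operatorname{tr}\big((\Theta\mathsf J)^T\Av E\big)$.

\begin{lemma}[Ward identity]\label{lem:ward}
Let $\lambda,\beta,Z$ be as in \eqref{eq:dress}, with $Z$ having entries in $\cA$, and let $E=D_\beta Z$. Then, for all $r$,
\[
|\Av E-m(E)\,\Theta\mathsf J|\le C\eps\|E\|_{[r]} .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:net} and the translation invariance of the mean, $\Av((U_iZ)^TU_iZ)=\Av(Z^TZ)$ for $i=1,2$. Subtracting, we find that $\Av((U_1Z+U_2Z)^TE)$ is antisymmetric. Since $\|U_1Z+U_2Z-2\Theta\|_\infty\le C\eps$, the symmetric part of $\Theta^T\Av E$ is at most $C\eps\|E\|_{[r]}$. Its antisymmetric part is $m(E)\mathsf J$.
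\end{proof}

\subsection{The propagator with infrared cutoff}

Let $G$ be the inverse Fourier transform of $\hat D_0(k)^{-1}$. By \eqref{eq:ell}, the derivatives of order $j$ of this symbol are bounded by $C_j|k|^{-1-j}$. A dyadic decomposition in $k$ gives
\begin{equation}\label{eq:G}
|\nabla^jG(x)|\le C_j(1+|x|)^{-1-j}.
\end{equation}
For $R\ge8$ let $G_R(x)=G(x)\,\phi(x/R)$, where $\phi$ is smooth, equals $1$ for $|x|\le\frac14$ and vanishes for $|x|\ge\frac12$. Define the matrix kernel $\chi_R$ by $D_0G_R=\delta_0-\chi_R$.

\begin{lemma}\label{lem:prop}
We have
\begin{equation}\label{eq:GR}
\|\nabla G_R*f\|_{[R]}\le C\|f\|_{[R]},\qquad\|G_R*f\|_\infty\le CR\sqrt{\log R}\,\|f\|_{[R]} .
\end{equation}
If $f$ has entries in $\cA_{K^2r}$ and $R\ge K^3r$, then
\begin{equation}\label{eq:gain}
\|\chi_R*f-\Av f\|_\infty\le C(r/R)^{1+\kappa}\|f\|_{[r]} .
\end{equation}
\end{lemma}

\begin{proof}
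The kernel $\chi_R=D_0(G-G_R)$ is supported in $\Lambda_R(0)$. Since $D_0$ is a combination of first differences, $\sum_x\chi_R(x)=1$, and by \eqref{eq:G} the entries of $\chi_R/C$ are test functions on scale $R$.

From $\hat G_R=\hat D_0^{-1}(1-\hat\chi_R)$ we see that convolution with $\nabla G_R$ is bounded on $\ell^2$, uniformly in $R$. Its range is at most $R$, and the first bound follows. The second follows from the Cauchy--Schwarz inequality and $\|G_R\|_2^2\le C\log R$.

Let $\pi_r$ be the uniform probability on $\Lambda_r(0)$. Then $\pi_r*f$ has entries in $\cA_{K^3r}$, has the same mean as $f$, and is bounded by $\|f\|_{[r]}$. So \eqref{eq:luck} gives \eqref{eq:gain} with $\chi_R*\pi_r$ in place of $\chi_R$. As $\pi_r$ is even, $|\chi_R-\chi_R*\pi_r|\le Cr^2R^{-4}$. This difference contributes at most $C(r/R)^2\|f\|_{[r]}$.
\end{proof}

We also need to approximate the coefficients of $D_\beta$. Both $\cos\theta_i$ and $\sin\theta_i$ are power series in $\lambda\varphi_i$. Their coefficients are continuous in $\beta$ near $\beta_0$, and the $n$-th is bounded by $C^n$. Put $\rho=r/(Kn^{\log_2K})$. For $n\ge1$, replace $\varphi_i^n$ by $\varphi_{i,\rho}^n\in\cA_r$ if $\rho\ge1$, and by $0$ otherwise. In both cases the error is at most $C^n\rho^{-1-\kappa}$. Summing over $n$ we obtain an operator $D^{(r)}_\beta$, continuous in $\beta$, which maps functions with entries in $\cA_r$ to functions with entries in $\cA_{K^2r}$, and satisfies
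\begin{equation}\label{eq:Dr}
D_\beta-D_\beta^{(r)}=\cO(|\lambda|r^{-1-\kappa}).
\end{equation}

\subsection{The flow of the mass}

\begin{proposition}[Zero modes]\label{prp:Z}
For every small enough $\eps>0$ and every $|\lambda|\le\eps^3$ there are $\beta_c$, with $|\beta_c-\beta_0|\le C\eps^2$, and a real $2\times2$ matrix function $Z$ with entries in $\cA$, such that
\[
D_{\beta_c}Z=0,\qquad\|Z-1\|_\infty\le2\eps .
\]
\end{proposition}

\begin{proof}
Let $L\ge K^3$ be a large integer with $L^{\kappa/4}\ge2$, to be chosen before $\eps$. Set
\[
r_h=(K^2L)^h,\qquad\eta_h=\eps^2r_h^{-1-\kappa/2},\qquad h=0,1,2,\dots
\]

\emph{Inductive assumptions.} We construct nested compact intervals $I_h$ and, for $\beta\in I_h$, matrices $Z_h$ with entries in $\cA_{r_h}$, continuous in $\beta$ in the sup norm. With $E_h=D_\beta Z_h$ and $m_h=m(E_h)$, they satisfy:
\begin{itemize}
\item[(a)] $Z_0=1$, and $\|Z_h-Z_{h-1}\|_\infty\le\eps\,r_{h-1}^{-\kappa/4}$ for $h\ge1$;
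\item[(b)] $\|E_h-m_h\Theta\mathsf J\|_{[r_h]}\le\eta_h/2$;
\item[(c)] $|m_h|\le\eta_h/10$, and $m_h$ takes the two values $\pm\eta_h/10$ at the two ends of $I_h$.
\end{itemize}
These imply $\|Z_h-1\|_\infty\le2\eps$ and $\|E_h\|_{[r_h]}\le\eta_h$.

\emph{The first scale.} Let $a=-\partial_\beta(\theta_1+\theta_2)>0$, computed at $\lambda=0$, $\beta=\beta_0$. For $|\beta-\beta_0|\le\eps^2/a$ we have $E_0=-a(\beta-\beta_0)\Theta\mathsf J+O(\eps^3)$ uniformly. So (b) holds, and by continuity (c) holds on a subinterval $I_0$.

\emph{The iterative step.} Let $\beta\in I_h$, $r=r_h$ and $R=Lr$. Define
\[
\tilde E=D^{(r)}_\beta Z_h,\qquad u=-G_R*\tilde E,\qquad Z_{h+1}=Z_h(1+u).
\]
The entries of $u$ lie in $\cA_{KR}$, so those of $Z_{h+1}$ lie in $\cA_{r_{h+1}}$. By \eqref{eq:Dr}, $\|E_h-\tilde E\|_\infty\le C\eps\eta_h$. Hence \eqref{eq:GR} gives
\[
\|\nabla u\|_{[R]}\le C\eta_h,\qquad\|u\|_\infty\le CL\,\eps^2r^{-\kappa/2}\sqrt{\log(Lr)}\le\tfrac12\eps\,r^{-\kappa/4},
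\]
if $\eps$ is small depending on $L$. This proves (a). Next, by \eqref{eq:dress} and $D_0u=-\tilde E+\chi_R*\tilde E$,
\[
E_{h+1}=\chi_R*\tilde E+(E_h-\tilde E)+E_hu+\cO(\eps)\nabla u .
\]
The last three terms are at most $C\eps\eta_h$ in the norm $\|\cdot\|_{[R]}$. By \eqref{eq:gain} and Lemma \ref{lem:ward}, the first differs from $m_h\Theta\mathsf J$ by at most $C(L^{-1-\kappa}+\eps)\eta_h$. Therefore, with $C$ independent of $L$,
\begin{equation}\label{eq:flow}
\|E_{h+1}-m_h\Theta\mathsf J\|_{[r_{h+1}]}\le C(L^{-1-\kappa}+\eps)(K^2L)^{1+\kappa/2}\,\eta_{h+1}\le\eta_{h+1}/20 ,
\end{equation}
on choosing first $L$ large and then $\eps$ small. In particular $|m_{h+1}-m_h|\le\eta_{h+1}/20$, and (b) follows. At the two ends of $I_h$, the continuous function $m_{h+1}$ has opposite signs and modulus at least $\eta_{h+1}/10$. So (c) holds on a subinterval $I_{h+1}$.

\emph{Conclusion.} Take $\beta_c\in\bigcap_hI_h$. By (a), $Z_h$ converges uniformly to a limit $Z$. Since $\|E_h\|_\infty\le r_h\eta_h\to0$, we have $D_{\beta_c}Z=0$.
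\end{proof}

From now on $|\lambda|\le\eps^3$, and $\beta_c$, $Z$ are as in Proposition \ref{prp:Z}. Section \ref{sec:exp} will show that $\beta_c$ is the transition point, so it is unique. As $\eps$ can be arbitrarily small, $\beta_c\to\beta_0$ when $\lambda\to0$.

By \eqref{eq:dress}, the dressed operator is
\begin{equation}\label{eq:L}
\cL w:=D_{\beta_c}(Zw)=D_0w+\cO(\eps)\nabla w .
\end{equation}
By \eqref{eq:ell} and \eqref{eq:G}, convolution with $\nabla G$ is a Calder\'on--Zygmund operator. So $D_0$ has a right inverse, defined up to constants, whose gradient is bounded on $\ell^2$ and $\ell^4$. By a Neumann series the same holds for $\cL$:
\begin{equation}\label{eq:Linv}
\cL\cL^{-1}f=f,\qquad\|\nabla\cL^{-1}f\|_q\le C\|f\|_q,\qquad q=2,4 .
\end{equation}

\subsection{The renormalized velocities}

For $\zeta=(1,\zeta_2)\in\C^2$, let $\cX$ be the complex solution with even components $Z\zeta$. Put $S=H[\cX,\cX]$ and $Q=H[\cX,\overline\cX]$. In the terminology of \cite{Ch}, $S$ is an s-embedding and $Q$ is its origami map. The real and imaginary parts of their gradients on $\Z^2$ belong to $\cA$, and
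\[
\Av\nabla_1Q=\Av\big(|\cX_0|^2-|\cX_1|^2\big),\qquad\Av\nabla_2Q=\Av\big(|\cX_0|^2-|\cX_3|^2\big).
\]
These are quadratic polynomials in the real and imaginary parts of $\zeta_2$. Their coefficients are within $C\eps$ of those of the pure critical model, where the polynomials are $1-|\mathsf c_1+\mathsf s_1\zeta_2|^2$ and $1-|\mathsf c_1\zeta_2-\mathsf s_1|^2$. The latter vanish at $\zeta_2=i$, with Jacobian $4\mathsf c_1\mathsf s_1\ne0$. We can thus fix $\zeta_2=i+O(\eps)$ so that
\begin{equation}\label{eq:flat}
\Av\nabla_1Q=\Av\nabla_2Q=0 .
\end{equation}
The velocities in Theorem \ref{thm:sle} are
\begin{equation}\label{eq:vel}
\mathsf v_1=\Av\nabla_1S=\Av\big(\cX_0^2-\cX_1^2\big),\qquad\mathsf v_2=\Av\nabla_2S=\Av\big(\cX_0^2-\cX_3^2\big).
\end{equation}
Let $\theta$ be the pure critical value of $\theta_1$. Uniformly in $x$,
\begin{equation}\label{eq:rhombic}
(\cX_0,\cX_1,\cX_2,\cX_3)=(1,\,e^{i\theta},\,i,\,ie^{i\theta})+O(\eps).
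\end{equation}
So $\mathsf v_1=1-e^{2i\theta}+O(\eps)$ and $\mathsf v_2=1+e^{2i\theta}+O(\eps)$, and $\mathsf M$ is invertible.

\section{Critical exponents}\label{sec:exp}

In this section $\beta=\beta_c+t$ with $|t|\le\eps$.

\subsection{The gap}

Since $(D_\beta-D_{\beta_c})Z-(D^0_t-D_0)=\cO(\eps|t|)$ as operators, \eqref{eq:L} gives
\[
D_\beta(Zw)=D^0_tw+\cO(\eps)\nabla w+\cO(\eps|t|)w .
\]
Let $t\ne0$. By \eqref{eq:ell}, the right-hand side equals $(1+T)D^0_tw$, where $T$ has norm at most $C\eps$ on $\ell^2$. Hence $D_\beta$ is invertible, and
\begin{equation}\label{eq:inv}
D_\beta^{-1}=Z\,(D_t^0)^{-1}(1+T)^{-1},\qquad\|D_\beta^{-1}\|\le C/|t| .
\end{equation}

\begin{lemma}\label{lem:CT}
If $D_\beta\psi=0$ on $\Lambda_n(y)$, $n\ge1$, and $|\psi|\le1$ on $\Lambda_{n+1}(y)$, then $|\psi(y)|\le Cn^{3/2}e^{-c|t|n}$.
\end{lemma}

\begin{proof}
This is the Combes--Thomas argument. We may assume $|t|n\ge1$. Let $f(x)=e^{-s|x-y|}$ on $\Lambda_n(y)$ and $f=0$ elsewhere, with $s\le1$. Then
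\[
c|t|\,\|f\psi\|_2\le\|D_\beta(f\psi)\|_2=\|[D_\beta,f]\psi\|_2\le Cs\|f\psi\|_2+C\sqrt n\,e^{-sn}.
\]
Take $s$ to be a small multiple of $|t|$.
\end{proof}

\subsection{Crossing estimates}

We use the following case of \cite[Theorem 1.2]{Ma}. Suppose that the quads of an s-embedding $S$ do not overlap, have inradii at least $c$, and cover a square of side $40\ell$. Suppose also that $|Q(v)-Q(v')|\le\frac12|S(v)-S(v')|$ whenever $|S(v)-S(v')|\ge C$. If $\ell\ge\ell_0(c,C)$, then the annulus between the concentric squares of sides $2\ell$ and $6\ell$, with free boundary conditions, contains an open circuit around its hole with probability at least $p_0>0$. The same holds for the dual model.

\begin{proposition}[Circuits]\label{prp:rsw}
Let $n\ge1$ and $n|t|\le c$. For every $y$ and every boundary condition, $\Lambda_{Cn}(y)\setminus\Lambda_n(y)$ contains an open circuit around $\Lambda_n(y)$ with probability at least $c$. The same holds for dual circuits.
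\end{proposition}

\begin{proof}
For bounded $n$ this follows from finite energy. For large $n$ we first find a solution at inverse temperature $\beta$ which satisfies \eqref{eq:rhombic} on $\Lambda=\Lambda_R(y)$, with $R=\eps/|t|$. (See \cite{Ma2} for a different construction of near-critical embeddings.) If $t=0$, take $\cX$. Otherwise take $Z(\zeta+w)$, where
\[
w=-\cL^{-1}\big[1_\Lambda(D_\beta-D_{\beta_c})Z(\zeta+w)\big],\qquad w(y)=0 .
\]
By Morrey's inequality and \eqref{eq:Linv} with $q=4$, the oscillation of $\cL^{-1}[1_\Lambda f]$ on $\Lambda_{R+1}(y)$ is at most $CR\sup_\Lambda|f|$. As $R|t|=\eps$, the equation is solved by contraction, with $|w|\le C\eps$ on $\Lambda_{R+1}(y)$.

By \eqref{eq:rhombic}, the piecewise affine extension of the associated map $S$ has derivative within $C\eps$ of a fixed invertible linear map. So it is bi-Lipschitz, and its quads are close to fixed rhombi and do not overlap. Also $|Q(v)-Q(v')|\le C\eps|v-v'|+C$. The quoted theorem applies, and monotonicity in the boundary conditions concludes the proof.
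\end{proof}

Circuits around consecutive points of a segment contain a circuit around the whole segment. So Proposition \ref{prp:rsw} also gives crossings of long rectangles. By the usual gluing with the FKG inequality, we join $x$ and $y$ to distance $\ell\asymp\min(n,1/|t|)$ at a polynomial cost, and then to each other by $O(n/\ell)$ crossings on scale $\ell$. This proves the lower bound in \eqref{eq:nu}, including the case $t=0$, and its dual version. At $\beta_c$, dual circuits in $c\log n$ disjoint annuli show that $x$ is joined to distance $n$ with probability at most $Cn^{-c}$, for any boundary condition. This proves the assertions of Theorem \ref{thm:exp}(i) for $\beta\le\beta_c$.

\subsection{Proof of Theorem \ref{thm:exp}}

Let $\mu_w$ be the disorder variable \cite{KC} at the dual site $w$, and let $\Psi_p=\sigma_{v^\circ}\mu_{v^\bullet}$ for a corner $p$. The following facts hold for arbitrary positive couplings; see \cite[Section 3]{CCK} and \cite[Sections 1.2 and 2.1]{Ch}.
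\begin{itemize}
\item[(F1)] $\langle\mu_w\mu_{w'}\rangle_\beta$ is the two-point function of the dual Ising model in its plus state.
\item[(F2)] $p\mapsto\langle\Psi_p\sigma_x\mu_w\rangle_\beta$ is bounded by one and satisfies \eqref{eq:prop} in every quad. It is a spinor, except for an additional change of sign around $x$ and around $w$.
\item[(F3)] If $x,w$ are the ends of a corner $q$, cutting along $q$ gives a spinor $\langle\Psi_p\Psi_q\rangle_\beta$. At $p=q$ it takes opposite values $\pm1$ in the two adjacent quads. It is antisymmetric in $p,q$, and four-point functions are given by the fermionic Wick rule.
\end{itemize}

\paragraph{Spin correlations.} Let $n=|x-y|$, $w=y+(\frac12,\frac12)$ and $w'=x+(\frac12,\frac12)$. We claim that
\begin{equation}\label{eq:od}
\langle\sigma_x\sigma_y\rangle_\beta\,\langle\mu_w\mu_{w'}\rangle_\beta\le Cn^{5/2}e^{-c|t|n}.
\end{equation}
We may assume that $n$ is large. Let $X(p)=\langle\Psi_p\sigma_x\mu_w\rangle_\beta$ and $Y(p)=\langle\Psi_p\sigma_y\mu_{w'}\rangle_\beta$. At the corner $q=(y,w)$, the modulus of $XY$ is the left-hand side of \eqref{eq:od}. Within distance $n/2$ of $y$, the product $XY$ branches only around $y$ and $w$. So it is single-valued off $q$, and it has opposite values on the two sides of $q$.

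Sum \eqref{eq:cons} over the quads in this region, with signs such that each inner corner cancels between its two quads. The corner $q$ contributes $2|XY(q)|$, and this is bounded by the sum of $|XY|$ over $O(n)$ boundary corners. These are at distance at least $n/4$ from the branch points. So (F2) and Lemma \ref{lem:CT} give \eqref{eq:od}.

If $t<0$, then $\langle\mu_w\mu_{w'}\rangle_\beta\ge\langle\mu_w\mu_{w'}\rangle_{\beta_c}\ge cn^{-C}$, and \eqref{eq:od} gives the upper bound in \eqref{eq:nu}. If $t>0$, then $\langle\sigma_x\sigma_y\rangle_\beta\ge cn^{-C}$, so dual connection probabilities decay exponentially, uniformly in the position. Hence, for some $N$ independent of $x$, no dual circuit surrounds $\Lambda_N(x)$ with probability at least $\frac12$. Opening all edges of this box and using the FKG inequality, we get $\inf_x\langle\sigma_x\rangle^+_\beta>0$. Monotonicity extends this to all $\beta>\beta_c$. Parts (i) and (ii) are proved.

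\paragraph{Specific heat.} Let $t\ne0$, and let $q$ be an odd corner. By (F3), the even components $\psi$ of $p\mapsto\langle\Psi_p\Psi_q\rangle_\beta$ solve $D_\beta\psi=\pm2\delta_q$. By Lemma \ref{lem:CT} this equation has only one bounded solution, so $\psi=\pm2D_\beta^{-1}(\cdot,q)$.

The energy $\mathcal E_e$ equals $\pm\Psi_{p_{00}}\Psi_{p_{01}}$. For disjoint quads, Wick's rule thus expresses $\langle\mathcal E_e;\mathcal E_f\rangle_\beta$, up to a sign, as a $2\times2$ determinant of two-point functions. By \eqref{eq:prop}, passing from the pair $p_{00},p_{01}$ to a pair of opposite corners produces a factor $\pm\sin\theta_e$. The truncated correlation is nonnegative by Griffiths' inequality. Therefore
\begin{equation}\label{eq:det}
\langle\mathcal E_e;\mathcal E_f\rangle_\beta=4\sin\theta_e\sin\theta_f\,\big|\det\big(D_\beta^{-1}(p,q)\big)_{p,q}\big| ,
\end{equation}
where $p$ runs over the two even corners of $e$, and $q$ over the two odd corners of $f$.

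By \eqref{eq:ell}, each row of $(D^0_t)^{-1}$ has $\ell^2$ norm at most $C\sqrt{\log(1/|t|)}$. By \eqref{eq:inv}, the corresponding row of $D_\beta^{-1}$ differs from it by at most $C\eps\sqrt{\log(1/|t|)}$ in $\ell^2$. Apply \eqref{eq:det} to both the modulated and the pure model, sum over $f$, and use the Cauchy--Schwarz inequality. This gives
\[
\big|\mathcal C_x(\beta_c+t)-\mathcal C^{\rm pure}(\beta_0+t)\big|\le C\eps\log(1/|t|)+C .
\]
By Onsager's solution \cite{On}, $\mathcal C^{\rm pure}(\beta_0+t)$ is asymptotic to a positive multiple of $\log(1/|t|)$. Taking $\eps$ and then $t_0$ small proves \eqref{eq:heat}. \qed

\section{The scaling limit}\label{sec:limit}

In this section $\beta=\beta_c$, and the lattice is drawn in $\C$ by means of $\mathsf M$. Distances and discs $B(z,\rho)$ are Euclidean in this picture. To a real solution $X$ with even components $\psi$ we associate the complex function $g=g[X]$ on the sites, defined by
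\[
\psi(x)=Z(x)\re\big(g(x)\zeta\big).
\]
Thus $w=\re(g\zeta)$ solves $\cL w=0$. Constant functions $g$ correspond to the solutions $\re(g\cX)$.

\subsection{Holomorphic limits}

Given $z_n\in\C$, $\rho_n\to\infty$ and real solutions $X_n$, define, by piecewise affine interpolation,
\[
g_n(z)=\rho_n^{1/2}g[X_n](z_n+\rho_nz),\qquad H_n(z)=H[X_n](z_n+\rho_nz).
\]

\begin{lemma}[Compactness]\label{lem:comp}
Let $V\subset\C$ be a simply connected domain. Suppose that on each compact subset of $V$ the functions $g_n$ are eventually defined and bounded in $L^2$. Then, along a subsequence, $g_n$ converges in $L^2_{\rm loc}(V)$ to a holomorphic function $g$, and $H_n$ converges locally uniformly, up to constants, to $\frac12\re\int g^2dz$.
\end{lemma}

\begin{proof}
By \eqref{eq:ell} and \eqref{eq:L}, $\|\nabla w\|_2\le C\|\cL w\|_2$ for finitely supported $w$. Applying this to a solution multiplied by a cutoff, we see that $g_n$ is bounded in $W^{1,2}_{\rm loc}$. So a subsequence converges in $L^q_{\rm loc}$ for all $q<\infty$.

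For corners $p$ near a site $x$ we have $X(p)=\re(g(x)\cX(p))+\cO(1)\nabla g$. Consequently
\[
\nabla_iH[X,\cX]=\tfrac12\big(g\nabla_iS+\bar g\,\nabla_iQ\big)+\dots,\qquad
\nabla_iH[X]=\tfrac12\big(\re(g^2\nabla_iS)+|g|^2\nabla_iQ\big)+\dots
\]
The omitted terms are bounded by nearby values of $C|\nabla g|$ and $C|g||\nabla g|$. After rescaling they are $O(\rho_n^{-1})$ in $L^1_{\rm loc}$. By Remark \ref{rem:ass}(iii), \eqref{eq:flat} and \eqref{eq:vel}, the bounded functions $\nabla_iS$ and $\nabla_iQ$ converge weakly to $\mathsf v_i$ and $0$.

Hence the differential of the rescaled $\rho_n^{-1/2}H[X_n,\cX]$ converges weakly to $\frac12g\,dz$. This form is therefore closed, which means that $g$ is holomorphic. Likewise $dH_n$ converges weakly to $\frac12\re(g^2dz)$. Since $g_n$ is bounded in $L^8_{\rm loc}$, the gradient of $H_n$ is bounded in $L^4_{\rm loc}$, and the convergence of $H_n$ is locally uniform. The same bound gives $X_n^2=O(\rho_n^{-1/2})$ locally, so sites and dual sites give the same limit.
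\end{proof}

\begin{lemma}[Local solutions]\label{lem:jet}
Let $z_n\in\C$, $\rho_n\to\infty$ and $\xi_0,\xi_1\in\C$. Along a subsequence there are real solutions $Y_n$ on $B(z_n,\rho_n)$ whose limit in Lemma \ref{lem:comp} satisfies $g(0)=\xi_0$ and $g'(0)=\xi_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:symbol}, for each $\xi\in\R^2$ there is a linear function $u$ with $D_0u=0$, $\nabla_1u=\xi$ and $|\nabla_2u|\le C|\xi|$. By \eqref{eq:L}, $|\cL u|\le C\eps|\xi|$. Let $B=B(z_n,2\rho_n)$ and
\[
w=\rho_n^{-3/2}\big(u-\cL^{-1}[1_B\,\cL u]\big),
\]
normalized to have zero average on $B$. Then $\cL w=0$ on $B$. By \eqref{eq:Linv} and the Poincar\'e inequality, Lemma \ref{lem:comp} applies, and $\re(g'\mathsf v_1\zeta)-\xi$ has norm at most $C\eps|\xi|$ in $L^2(B(0,1))$. The mean value property gives $|\re(g'(0)\mathsf v_1\zeta)-\xi|\le C\eps|\xi|$. So the two coordinate vectors $\xi$ give values of $g'(0)$ which are independent over $\R$. Take real combinations and add a constant.
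\end{proof}

\subsection{Boundary values}

Two vertices are \emph{neighbours} if they belong to a common quad. For a set $U$ of vertices, $\partial U$ is the set of its neighbours outside $U$. The next lemma is a version of \cite[Proposition 2.11]{Ch}.

\begin{lemma}[Comparison principle]\label{lem:max}
Let $U$ be finite. Let $X,Y$ be real solutions, each on a simply connected region containing all quads at the vertices of $U$. Then $W=H[X]-H[Y]$ satisfies $\max_UW\le\max_{\partial U}W$.
\end{lemma}

\begin{proof}
Let $P=X+Y$ and $N=X-Y$, so that $W(v^\bullet)-W(v^\circ)=PN$. Adding $\re(\xi\cX)$ to $Y$, with $\xi$ small and generic, we may assume that $P$ and $N$ do not vanish.

Suppose that the maximum over $U\cup\partial U$ is attained at $v_0^\bullet\in U$. Then $PN>0$ at its four corners. Since $P$ changes sign after a full turn, some quad at $v_0^\bullet$ has $P(p_{00})P(p_{01})<0$, and the same holds for $N$. By \eqref{eq:prop},
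\[
P(p_{10})=\big(P(p_{00})-\cos\theta_eP(p_{01})\big)/\sin\theta_e
\]
has the sign of $P(p_{00})$ and a larger modulus, and likewise for $N$. So $W(v_1^\bullet)>W(v_0^\bullet)$, a contradiction. For a maximum at a site, replace $N$ by $-N$ and exchange sine and cosine.
\end{proof}

Now let $(\Omega,a,b)$ be a Dobrushin domain. Fix a lift of $b$ and continue it along $\Gamma$. For a lifted corner $p$, Smirnov's observable is
\[
X(p)=\mathbb E\big[\pm1_{p\in\Gamma}\big],
\]
with the sign $+$ if the two lifts of $p$ agree modulo $4\pi$. For arbitrary couplings, it satisfies \eqref{eq:prop} in every quad contained in $\overline\Omega$, and $H=H[X]$ can be normalized to be $0$ on the wired arc and $1$ on the free arc \cite{Sm,CS,Ch}.

Call a vertex of $\overline\Omega$ \emph{regular} if its four quads lie in $\overline\Omega$. An irregular vertex lies on an arc, or is joined to one by a corner $p$. In the second case $H$ equals $X(p)^2$ or $1-X(p)^2$ there. Lemma \ref{lem:max}, with one of the two solutions equal to zero, now gives $0\le H\le1$.

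We say that $v'$ is \emph{accessible} from $v$ in a set $B$ if they are joined by a chain of neighbours in $B$, all regular except possibly $v'$.

\begin{lemma}\label{lem:exit}
There is $\rho_0$ such that the following holds in every Dobrushin domain, for $\rho\ge\rho_0$. Let $v$ be a vertex with $|v-z|\le3\rho$. Let $H^*$ be an upper bound for $H$ on the vertices accessible from $v$ in $B(z,5\rho)$. Then one of these vertices, $v'$, is irregular or has $|v'-z|\le\rho$, and satisfies
\[
H^*-H(v')\le72\,\big(H^*-H(v)\big).
\]
The same holds with $1-H$ in place of $H$.
\end{lemma}

\begin{proof}
Call a vertex a \emph{target} if it is irregular or within distance $\rho$ of $z$. We may assume that $v$ is not a target. Let $U$ be the connected component of $v$ among the regular vertices in $\{\rho<|\cdot-z|<4\rho\}$. The set $\partial U$ contains a target, as one sees from the point of $U$ nearest to $z$. Let $s$ be the minimum of $H^*-H$ over the targets in $\partial U$. We may assume $s>0$. Put
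\[
\tilde H=\frac{H-H^*}s,\qquad\mathsf b(\xi)=\frac1{24}-\frac1{2|\xi|^2},\qquad\xi=\frac{\cdot-z}\rho .
\]
Up to a constant, $\tilde H=H[X/\sqrt s]$. At the targets in $\partial U$ we have $\tilde H\le-1$ and, for large $\rho$, $\mathsf b\ge-\frac12$. On the rest of $\partial U$ we have $\tilde H\le0$ and $\mathsf b\ge\frac1{96}$. So $\tilde H-\mathsf b\le-\frac1{96}$ on $\partial U$. As $\mathsf b\le-\frac1{72}$ at $v$, it suffices to show that $\tilde H\le\mathsf b$ on $U$.

Suppose this fails along a sequence with $\rho_n\to\infty$. Then $\tilde H-\mathsf b$ has a positive maximum at some $v_n\in U$. We may assume that the rescaled positions of $v_n$ converge to $\xi_*$, with $1\le|\xi_*|\le4$. Since $\partial\mathsf b(\xi_*)\ne0$, Lemma \ref{lem:jet} gives solutions $Y_n$ around $v_n$ whose limit has
\[
g(0)^2=4\,\partial\mathsf b(\xi_*),\qquad g(0)g'(0)=2\,\partial^2\mathsf b(\xi_*).
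\]
Normalize $H[Y_n]$ to equal $\mathsf b$ at $v_n$. By Lemma \ref{lem:comp} and Taylor's formula, $H[Y_n]-\mathsf b$ converges uniformly near $\xi_*$ to a function of the form
\[
-\tfrac14\Delta\mathsf b(\xi_*)\,|\xi-\xi_*|^2+O(|\xi-\xi_*|^3).
\]
Since $\Delta\mathsf b<0$, this is positive for $0<|\xi-\xi_*|\le2\sigma$, for some $\sigma>0$.

Let $U'=U\cap B(v_n,\sigma\rho_n)$ and $W=\tilde H-H[Y_n]$, so that $W(v_n)>0$. For large $n$, we have $W<0$ on $\partial U'\cap\partial U$. On $\partial U'\cap U$ we have $W<\tilde H-\mathsf b\le W(v_n)$. This contradicts Lemma \ref{lem:max}. For $1-H$, replace $g$ by $ig$ and exchange the two solutions in Lemma \ref{lem:max}.
\end{proof}

\begin{proposition}[Boundary regularity]\label{prp:bd}
Suppose that no curve in $\overline\Omega\cap B(v_0,d)$ joins the vertex $v_0$ to the free arc. Then
\[
H(v_0)\le C\Big(\frac{1+\dist(v_0,\partial\Omega)}d\Big)^c .
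\]
The same holds for $1-H$, with the two arcs exchanged.
\end{proposition}

\begin{proof}
We may assume that $d$ is large. As in \cite{Ch}, we control the boundary layer by crossing estimates. Let $v'$ be an irregular vertex accessible from $v_0$ in $B(v_0,d/2)$. Either it lies on the wired arc, and $H(v')=0$, or it is a dual site next to that arc. In the second case $H(v')$ is at most the probability that a dual path joins $v'$ to the free arc. Such a path travels a distance $d/2$ through a region where the only boundary is wired. By monotonicity and Proposition \ref{prp:rsw},
\begin{equation}\label{eq:layer}
H(v')\le Cd^{-c}.
\end{equation}

Fix points $\xi_0=0,\xi_1,\dots,\xi_N$, with $|\xi_j-\xi_{j-1}|\le2$, along a large polygonal line which goes around the origin and crosses itself at a right angle. If the line is large enough, every curve made of consecutive pieces in $B(\xi_1,5),\dots,B(\xi_N,5)$ contains a loop winding around the unit disc. Let $A=5+\max_j|\xi_j|$.

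Let $H^*(\rho)$ be the maximum of $H$ over the vertices accessible from $v_0$ in $B(v_0,\rho)$. Suppose that $\rho_0+\dist(v_0,\partial\Omega)\le\rho\le d/(2A)$. Start from a vertex attaining $H^*(\rho)$, and apply Lemma \ref{lem:exit} successively with centres $v_0+\rho\xi_j$ and with the bound $H^*(A\rho)$. An irregular vertex $v'$ must be reached within $N$ steps. Otherwise $\Omega$ would contain a loop winding around a point of $\partial\Omega$. Thus
\[
H^*(A\rho)-H(v')\le72^N\big(H^*(A\rho)-H^*(\rho)\big).
\]
By \eqref{eq:layer}, $H^*(\rho)\le(1-72^{-N})H^*(A\rho)+Cd^{-c}$. Iterating this inequality proves the claim. The proof for $1-H$ is dual.
\end{proof}

\begin{proposition}[Convergence of the observable]\label{prp:obs}
Let $\rho_n\to\infty$ and $z_n=0$. Let $(\Omega_n,a_n,b_n)$ be Dobrushin domains whose dilations by $\rho_n^{-1}$ are uniformly bounded and converge in the Carath\'eodory sense to $(\Omega,a,b)$, with distinct prime ends $a,b$. Let $\Phi$ map $\Omega$ conformally onto $\R\times(0,1)$, sending the wired arc to $\R$ and the free arc to $\R+i$. Then, for suitable signs, $\pm g_n\to\sqrt{-2i\Phi'}$ in $L^2_{\rm loc}(\Omega)$.
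\end{proposition}

\begin{proof}
We first bound $g=g[X]$ in an arbitrary Dobrushin domain. Call $(z,\rho)$ admissible if $\rho\ge1$ and $B(z,4\rho)$ lies in the domain. Let $\mathcal N(z,\rho)=\rho^{-1}\sum_{B(z,\rho)}|g|^2$. We claim that for each $\eta>0$ there is $C_\eta$ such that, for all admissible pairs,
\begin{equation}\label{eq:absorb}
\mathcal N(z,\rho)\le C_\eta+\eta\,\mathcal N(z,2\rho).
\end{equation}
Otherwise there are examples with $\mathcal N(z,\rho)\to\infty$ and $\mathcal N(z,2\rho)\le\mathcal N(z,\rho)/\eta$. Since $|X|\le1$, also $\rho\to\infty$. Divide $X$ by $\mathcal N(z,\rho)^{1/2}$ and apply Lemma \ref{lem:comp} in $B(0,2)$. The limit $g$ is nonzero, while $\re\int g^2dz$ is constant because $0\le H\le1$. This is impossible.

Let $\mathcal N^*<\infty$ be the supremum of $\mathcal N$ over admissible pairs. For $\rho\ge4$, covering $B(z,2\rho)$ by admissible discs of radius $\rho/4$ gives $\mathcal N(z,2\rho)\le C\mathcal N^*$. For $\rho\le4$ we have $\mathcal N(z,\rho)\le C$. Taking $\eta$ small in \eqref{eq:absorb}, we get $\mathcal N^*\le C$.

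Lemma \ref{lem:comp} now applies to $g_n$ in $\Omega$. Along a subsequence, $H_n$ converges to a harmonic function $H_\infty=\frac12\re\int g^2dz$ with values in $[0,1]$. Let $f_n\to f$ be the Riemann maps from the unit disc onto $\rho_n^{-1}\Omega_n$ and $\Omega$. By Beurling's estimate \cite{Po}, a curve of diameter $s$ ending on the boundary has a preimage under $f_n$ of diameter $O(\sqrt s)$. Hence, for $\xi$ near an interior point of the wired arc of the circle, Proposition \ref{prp:bd} applies at $\rho_nf(\xi)$ with $d/\rho_n$ bounded below, uniformly in $\xi$. As $\xi$ tends to that point, $\dist(f(\xi),\partial\Omega)\to0$, so $H_\infty(f(\xi))\to0$. Likewise $H_\infty\to1$ on the free arc. Therefore $H_\infty=\operatorname{Im}\Phi$, that is, $g^2=-2i\Phi'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sle}}

It remains to run the martingale argument of \cite{CDHKS}. The domain left after exploring part of $\Gamma$ is again a Dobrushin domain. In it, an unforced crossing of an annulus requires a dual crossing between wired boundaries, or an open crossing between free boundaries. So Proposition \ref{prp:rsw} and monotonicity give the crossing condition of Kemppainen and Smirnov \cite{KS}.

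By their theorem, the conformal images of the curves in the disc are tight. Every subsequential limit is a Loewner curve with a continuous driving function $W_s$, and the driving functions converge jointly with the curves. The Riemann maps of our domains converge uniformly on the closed disc by Rad\'o's theorem \cite{Po}, so it suffices to identify $W$.

Map the domain onto the upper half-plane, with $a\mapsto0$ and $b\mapsto\infty$. Stop the curve when its image leaves the disc of radius $T$. Take a point $z$ whose image $\xi$ has $|\xi|>10T$, and a small disc $B$ around $z$. Let $X^{(j)}$ be the observable of the domain left after $j$ steps. On the corners of $\delta^{-1}B$, it is the conditional expectation of $\pm1_{p\in\Gamma}$ given these steps. So the average $\mathcal M_j$ of $\delta^{-1/2}g[X^{(j)}]$ over $\delta^{-1}B$ is a martingale.

By Proposition \ref{prp:obs}, Carath\'eodory compactness and the mean value property, $\mathcal M_j=\pm\sqrt{-2i\Phi_j'(z)}+o(1)$, uniformly up to the stopping time. The square root is bounded away from $0$ and $\infty$, and changes by $o(1)$ in one step. Each possible step has conditional probability bounded below, so the martingale property forces the sign to stay constant.

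Let $\mathsf g_s$ be the Loewner maps of the limiting curve. Passing to the limit, the stopped process
\[
\Big(\frac{\mathsf g_s'(\xi)}{\mathsf g_s(\xi)-W_s}\Big)^{1/2}=\xi^{-1/2}\Big(1+\frac{W_s}{2\xi}+\frac{3W_s^2-16s}{8\xi^2}+O_T(|\xi|^{-3})\Big)
\]
is a martingale. Letting $\xi\to\infty$ and then $T\to\infty$, we find that $W_s$ and $W_s^2-\frac{16}3s$ are continuous local martingales. By L\'evy's theorem, $W$ is $\sqrt{16/3}$ times a Brownian motion. \qed

\appendix

\section{Proof of Proposition \ref{prp:ex}}\label{app:ex}

Here the constants depend on the example. In cases (a) and (b), let $\cA_r$ be the space of functions of the letters, or of the increments, within distance $r$ of $x$. Items (i) and (iii) of Assumption \ref{ass} are then clear for large $K$, and only \eqref{eq:luck} needs a proof.

\paragraph{Substitutions.} Consider first one sequence, with Perron eigenvalue $\varrho$. There are nested partitions of $\Z$ into intervals of level $j\ge0$, each carrying the $j$-th image of a letter and having length $\asymp\varrho^j$ \cite{Qu}. Label each interval by its letter and that of the next interval. Say that a function has level $j$ if its value at $x$ depends only on the label of the level-$j$ interval containing $x$ and on the position of $x$ in it. Such a function also has level $j+1$. Up to a translation, a function of a window of radius $r$ has level $k$, with $\varrho^k\asymp r$.

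Let $f$ have level $k$ and $\|f\|_\infty\le1$. Its sums over the intervals of level $j\ge k$ form a vector indexed by labels, which evolves with $j$ by the transposed two-letter matrix. Subtracting a constant $\Av f$, we may assume that this vector has no Perron component. It is then $O(\varrho^{k-\kappa(j-k)})$ for some $\kappa\in(0,1)$.

Let $\Pi_j$ be the average over the intervals of level $j\ge k$, and let $\Pi_{k-1}$ be the identity. Then $\Pi_{j-1}f-\Pi_jf$ has zero sum on each interval of level $j$. Hence
\[
f=\sum_{j\ge k}\nabla f_j,\qquad f_j\text{ of level }j,\qquad\|f_j\|_\infty\le C\varrho^{k-\kappa(j-k)} .
\]
Let $\chi$ be supported on an interval of length $O(R)$, with $|\nabla^i\chi|\le R^{-1-i}$ for $i\le2$. Summation by parts gives $|\sum\chi f|\le C\varrho^k/R$, using one derivative of $\chi$. We apply this first bound again, to $f_j-\Av f_j$ and $R\nabla\chi$, and obtain
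\[
\Big|\sum\chi f\Big|\le\frac CR\sum_{j\ge k}\varrho^{k-\kappa(j-k)}\min(1,\varrho^j/R)\le C(\varrho^k/R)^{1+\kappa}.
\]

In two dimensions, let $\bar f(x_2)$ be the mean of $f(\cdot,x_2)$. It is a function of the window of $w^{(2)}$ around $x_2$. Apply the one-dimensional bound to $f-\bar f$ on each row, and to $\bar f$ on each column. This gives \eqref{eq:luck}.

Finally, if all images begin with the same letter, the column of the two-letter matrix indexed by a word depends only on its first letter. This matrix and the substitution matrix are then products of the same two factors in opposite orders, so they have the same nonzero spectrum.

\paragraph{Discrete planes.} Let $b(\xi)=\xi-\lfloor\xi\rfloor-\frac12$. A function $f\in\cA_r$ is a right-continuous step function of $\vartheta+\alpha\cdot x$ on the circle, with jumps at the points $-\alpha\cdot y$, $|y|\le r$. Hence
\[
f(x)-\Av f=\sum_{|y|\le r}a_y\,b\big(\vartheta+\alpha\cdot(x+y)\big),\qquad\sum_ya_y=0,\qquad|a_y|\le2\|f\|_\infty .
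\]
The sum in \eqref{eq:luck} therefore equals $\sum_ya_y\sum_x[\chi(x-y)-\chi(x)]\,b(\vartheta+\alpha\cdot x)$. The bracket is $C(r/R)\tilde\chi$, where $\tilde\chi$ is supported in a box of radius $2R$ and $|\nabla^j\tilde\chi|\le R^{-2-j}$ for $j\le3$. So \eqref{eq:luck} follows, with $(r/R)^3$ on the right, once we show that
\begin{equation}\label{eq:saw}
\Big|\sum_x\tilde\chi(x)\,b(\vartheta+\alpha\cdot x)\Big|\le C/N,\qquad N=R^2 .
\end{equation}

Replace $b$ by its average over intervals of length $2/N$. This changes it only within $1/N$ of the integers. The points $\vartheta+\alpha\cdot x$ in the sum are $c/N$-separated modulo one, so at most $C$ terms change. The new function has zero mean, and Fourier coefficients bounded by $\min(1/|n|,N/n^2)$. It remains to estimate
\[
\sum_{n\ne0}\min\Big(\frac1{|n|},\frac N{n^2}\Big)\big(1+R\dist(n\alpha,\Z^2)\big)^{-3}.
\]
By Khintchine's transference principle \cite{Ca}, $\dist(n\alpha,\Z^2)\ge c|n|^{-1/2}$. So the points $n\alpha$ with $T\le|n|<2T$ are $cT^{-1/2}$-separated from each other and from $0$ on the torus. They contribute at most $CT^{1/2}N^{-3/2}$ if $T\le N$, and at most $C/T$ if $T>N$. Summing over dyadic $T$ proves \eqref{eq:saw}.

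\paragraph{Quasi-periodic couplings.} Let $\cA_r$ consist of the real trigonometric polynomials of degree at most $r^{1/\tau}$, evaluated at $\vartheta+x_1\alpha_1+x_2\alpha_2$. Item (i) holds if $K\ge2^\tau$. Item (iii), with $\kappa=\min(1,s/\tau-1)$, is Jackson's approximation theorem.

For $f\in\cA_r$, all frequencies of $f-\Av f$ are at distance at least $c/r$ from $0$. Cut off the inverse of the lattice Laplacian $\Delta$ smoothly below this distance. A dyadic decomposition shows that the resulting kernel $\mathcal G$ has $\|\mathcal G\|_1\le Cr^2$, and we have $f-\Av f=\Delta(\mathcal G*f)$. The left-hand side of \eqref{eq:luck} is therefore at most $\|\Delta\chi\|_1\|\mathcal G\|_1\|f\|_\infty\le C(r/R)^2\|f\|_\infty$. \qed

\end{document}
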